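\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}

\title[The local lifting problem for metacyclic groups]{A short solution of the local lifting problem for $C_q\rtimes C_m$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{Local lifting problem, KGB obstruction, generalized Oort conjecture, dihedral group, Cartier operator, Artin--Hasse exponential}
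\subjclass{14H37, 12F10; 13F35, 14H30}

\begin{abstract}
Kontogeorgis and Terezakis asserted that a local $D_{125}$-action with lower jumps $9,189,4689$ does not lift to characteristic zero. This assertion is false. We give a short proof of the correct criterion: for $q$ a power of the characteristic $p$ and $m$ prime to $p$, a local action of $C_q\rtimes C_m$ lifts if and only if the group is cyclic or the first jump is $-1$ modulo $m$. The branch points of the lift are found by a dimension count in characteristic $p$ and carried to characteristic zero by Fontaine's map $\theta$. No earlier lifting theorem is used, so the Oort conjecture is reproved along the way.
\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>0$. A \emph{local action} of a finite group $G$ is a faithful action on $k[[t]]$ by $k$-automorphisms. It \emph{lifts} if it is the reduction of an action by $R$-automorphisms on $R[[T]]$, for some discrete valuation ring $R$ that is a finite extension of $W(k)$. If all its local actions lift, $G$ is a \emph{local Oort group}.

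We consider the groups $G=C_q\rtimes C_m$, where $q=p^h$, $h\geq1$ and $p\nmid m$. Cyclic groups are local Oort groups. This was the Oort conjecture, proved for $h=1$ by Sekiguchi, Oort and Suwa \cite{SOS}, for $h=2$ by Green and Matignon \cite{GM}, and in general by Obus and Wewers \cite{OW} and Pop \cite{Pop}. For non-cyclic $G$, the KGB obstruction of \cite{CGH} vanishes exactly when the first ramification jump of $C_q$ is $-1$ modulo $m$, see \cite[Prop.~5.9]{Ob12}. The generalized Oort conjecture \cite{Ob17} says that the action then lifts. The case $h=1$ is due to Bouw, Wewers and Zapponi \cite{BW,BWZ}, and further cases were obtained in \cite{Ob17,DDKOT}.

The main result claimed by Kontogeorgis and Terezakis \cite{KT} is an additional obstruction, together with a counterexample to this conjecture: a $D_{125}$-action with lower jumps $9,189,4689$. \emph{That result is false, so no proof of it can be given.} Dang and Vasiu \cite{DV} located the error in its proof. Hayashi \cite{Ha} then proved that all local $D_q$-actions lift for $p$ odd, after Kalita and Ray \cite{KR} had treated $D_{p^2}$. A later version of \cite{KR} states the conjecture as a theorem for all $C_q\rtimes C_m$.

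In this article we give a simpler proof of the statement that replaces the claim of \cite{KT}. It decides the lifting problem for every local action of these groups.

\begin{theorem}\label{th:main}
Consider a local action of $G=C_q\rtimes C_m$, and let $u_1$ be the first ramification jump of $C_q$. The action lifts if and only if $G$ is cyclic or $u_1\equiv-1\pmod m$.
\end{theorem}

\begin{corollary}\label{cor:dihedral}
For $p$ odd, the dihedral group $D_q$ of order $2q$ is a local Oort group. In particular, every local $D_{125}$-action with lower jumps $9,189,4689$ lifts.
\end{corollary}

What is new here is the proof. The arguments of \cite{Ha,KR} start from the inductive method of \cite{OW,Ob17}. Hayashi's, for instance, uses Obus's reduction to small jumps, which rests on the Oort conjecture, and the theorem of Bouw and Wewers as its base case. Its inductive step uses Kato's refined Swan conductors, a minimization of radii and a recurrence for intersection multiplicities. We need none of these, and we treat all $p$, $m$ and all jumps at once. Beyond standard facts on Witt vectors, local rings and curves, we quote only the conductor formula of Artin--Schreier--Witt theory and the existence of Fontaine's map $\theta$. We obtain no bound on the ring $R$.

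The idea is to lift the Harbater--Katz--Gabber (HKG) cover of the action to a Kummer cover
\[
y^q=\prod_a(1-a^\sharp/x)^{e(a)},\qquad a^\sharp=\theta([a]),
\]
where the elements $a$ lie in a valuation ring of characteristic $p$. In section \ref{sec:HKG} we encode the action in a differential form $\eta$. In section \ref{sec:log} we solve a congruence of the shape
\[
\sum_a e(a)\frac{dx}{x-[a]}\equiv\mu\cdot(\text{a lift of }\eta)\pmod q
\]
with the number of points prescribed by the ramification. Here $\mu$ is a fixed constant, and the solution comes from Krull's principal ideal theorem. In section \ref{sec:Kummer} we show that this congruence forces the Kummer cover to have the desired reduction birationally. A comparison of genera in section \ref{sec:lift} finishes the proof.

Several ingredients have a history. Adding branch points one level at a time, subject to equations involving the Cartier operator, is the plan of \cite{OW,Ob17}. Such equations are put in polynomial form in \cite{DDKOT}, and \cite{KR} lifts solutions by flatness in place of a Jacobian condition. The comparison of genera is the global form of the different criterion of \cite{GM}. Section \ref{sec:Kummer} adapts the primary elements of Hasse, Shafarevich and Vostokov \cite[Ch.~VI]{FV}; related exponentials connect Kummer and Artin--Schreier--Witt theory in \cite{Ma,Pu}. Corry \cite{Co} applied the field of norms to the local lifting problem. To our knowledge, the reduction to the above congruence and the dimension count that solves it are new.

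\section{Notation}

Write
\[
G=\langle\sigma,\tau\mid\tau^q=\sigma^m=1,\ \sigma\tau\sigma^{-1}=\tau^\alpha\rangle .
\]
Put $W=W(k)$. On Witt vectors, $\phi$ is the Frobenius and $[\,\cdot\,]$ is the Teichm\"uller map. Roots of unity in $k$ are identified with their Teichm\"uller lifts.

Let $\Lambda$ be the integral closure of $k[[\varpi]]$ in an algebraic closure of $k((\varpi))$. It is a perfect valuation ring, with maximal ideal $\fm$ and residue field $k$. The ring $A=W(\Lambda)$ is local and $p$-torsion free, and $A/pA=\Lambda$. A bar denotes either of the reductions $A\to W$ and $\Lambda\to k$. Set
\[
\epsilon=1+\varpi,\qquad \mu=[\epsilon]-1,\qquad \mu'=\phi^{-1}(\mu),\qquad \xi=\sum_{i=0}^{p-1}[\epsilon^{i/p}].
\]
Then $\mu=\xi\mu'$, $\bar\mu=\bar\mu'=0$ and $\bar\xi=p$. Modulo $p$, the elements $\mu,\mu',\xi$ become $\varpi,\varpi^{1/p},\varpi^{1-1/p}$. In particular they are non-zero-divisors on every $A/p^nA$.

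Let $\cO$ be the valuation ring of a completed algebraic closure of $\Frac W$. We use the following classical facts, see \cite[\S1.2]{Fo} and \cite[\S3]{Sch}. The monoid $\cO^\flat=\varprojlim_{c\mapsto c^p}\cO$ is naturally a $k$-algebra and a complete valuation ring with algebraically closed fraction field. Its absolute value is $|a|=|a^\sharp|$, where $a^\sharp$ is the initial component of $a$. There is a $W$-algebra homomorphism $\theta\colon W(\cO^\flat)\to\cO$ with $\theta([a])=a^\sharp$.

Send $\epsilon$ to a compatible system of roots of unity of orders $1,p,p^2,\dots$. This embeds $k[[\varpi]]$ in $\cO^\flat$, and we extend the embedding to $\Lambda$. We obtain $\theta\colon A\to\cO$ such that $0<|a^\sharp|<1$ for $0\neq a\in\fm$, and
\begin{equation}\label{eq:theta}
\theta(\phi^i\mu)=0\quad(i\geq0),\qquad \theta(\xi)=0,\qquad \theta(\phi^i\xi)=p\quad(i\geq1).
\end{equation}

\section{HKG-covers and their differential form}\label{sec:HKG}

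Fix a local $G$-action. Since $p\nmid m$, we can write $k[[t]]^{C_q}=k[[x]]$ with $\sigma x=\zeta x$, where $\zeta$ is a primitive $m$-th root of unity. Let $u_1<\dots<u_h$ be the upper jumps of $k((t))/k((x))$. Put $N_n=u_n+1$ and $N_0=0$. The following normal form is well known, cf.\ \cite{KW}.

\begin{lemma}\label{lem:form}
There is $z\in W_h(k((t)))$ with
\[
\tau z=z+1,\qquad \phi z-z=\sum_{r>0,\ p\nmid r}f_r[x]^{-r},
\]
where the $f_r\in W_h(k)$ are almost all zero. The $f_r$ are unique, and
\begin{equation}\label{eq:jumps}
u_n=\max\{rp^{\,n-1-v_p(f_r)}:v_p(f_r)<n\}\qquad(1\leq n\leq h).
\end{equation}
Moreover $\alpha\sigma z-z\in\Z/q\Z$, and $\zeta^r=\alpha$ in $k$ whenever $f_r\neq0$.
\end{lemma}

\begin{proof}
Artin--Schreier--Witt theory gives $z$ with $\tau z=z+1$. The vector $\phi z-z$ lies in $W_h(k((x)))$, and the choice of $z$ changes it by an arbitrary element of the image of $\phi-1$. Write $\sim$ for congruence modulo this image, and $V$ for the Verschiebung. Every vector is a finite sum of terms $V^i[cx^{-r}]$ with $r>0$, plus an element of $W_h(k[[x]])$. The latter is $\sim0$ by Hensel's lemma. The relations
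\[
V^i[cx^{-r}]\sim p^i[c][x]^{-r},\qquad b[x]^{-pr}\sim\phi^{-1}(b)[x]^{-r}
\]
now give the required form.

The conductor formula \cite[Th.~1.1]{Ga} says the following. If $g_1,\dots,g_n$ are polynomials in $x^{-1}$ with all exponents prime to $p$, then the character of $(g_1,\dots,g_n)$ has Swan conductor $\max_jp^{n-j}\deg g_j$. For $f_r=\sum p^i[c_i]$ we have $f_r[x]^{-r}\sim(c_0x^{-r},c_1x^{-r},\dots)$. So modulo $p^n$ the character of this term is trivial if $v_p(f_r)\geq n$, and has conductor $rp^{n-1-v_p(f_r)}$ otherwise. These numbers are distinct, so the conductor of the sum is their maximum. This proves \eqref{eq:jumps}. It also shows that a non-zero sum of this form is never $\sim0$, which gives uniqueness.

Finally, $z'=\alpha\sigma z$ satisfies $\tau^\alpha z'=z'+\alpha$, hence $\tau z'=z'+1$. By uniqueness $\alpha\zeta^{-r}f_r=f_r$ for all $r$, and so $z'-z$ is fixed by $\phi$. The last two assertions follow.
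\end{proof}

The field generated over $k(x)$ by the components of $z$ is therefore stable under $G$. Its smooth projective model $X$ is the \emph{HKG-curve} of the action. The $C_q$-cover $X\to\PP^1$ is unramified outside $x=0$. Above $x=0$ there is a single point $P_0$, with completed local ring $k[[t]]$. By the Riemann--Hurwitz and conductor-discriminant formulas, the genus $g$ of $X$ is given by
\begin{equation}\label{eq:genus}
2g-2=-2q+\sum_{n=1}^h(p^n-p^{n-1})N_n .
\end{equation}

\emph{Until the end of section \ref{sec:Kummer} we assume $u_1\equiv-1\pmod m$.} Since $f_{u_1}\neq0$, lemma \ref{lem:form} gives $\zeta^{-1}=\alpha\in\F_p$. Hence $m\mid p-1$, and $f_r=0$ unless $r\equiv-1\pmod m$. In particular $m$ divides every $N_n$.

For $S\in\{A,W,\Lambda,k\}$ put $\Omega_S=x^{-m}S[[x^{-m}]]\,dx$, and define
\[
\cC\Big(\sum_{r\geq0}c_rx^{-r}\frac{dx}{x}\Big)=\sum_{r\geq0}\phi^{-1}(c_{pr})x^{-r}\frac{dx}{x}.
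\]
This operator is $\phi^{-1}$-linear, and it preserves $\Omega_S$ because $p\equiv1\pmod m$. For a monic $Q\in S[x^m]$ let
\[
\Omega_S(Q)=\{\omega\in\Omega_S:Q\omega\in S[x]\,dx\}.
\]
It consists of the forms $P\,dx/Q$ with $P\in S[x^m]$ and $\deg P<\deg Q$, so it is free of rank $(\deg Q)/m$.

For $S=\Lambda$ or $k$, the operator $\cC$ is the usual Cartier operator. It preserves $\Omega_S(Q)$, since $\cC(P\,dx/Q)=\cC(PQ^{p-1}dx)/Q$. It lowers the order of every multiple pole and takes $p$-th roots of residues. Hence a form $\omega\in\Omega_\Lambda(Q)$ with $\cC\omega=\omega$ can be written as
\begin{equation}\label{eq:log}
\omega=\sum_{Q(a)=0}e(a)\frac{dx}{x-a},\qquad e(a)\in\F_p .
\end{equation}
Here $e(\zeta a)=\zeta e(a)$, because $\omega/dx$ is a function of $x^m$.

Lift the $f_r$ to $W$, lifting zero to zero, and put
\[
f=\sum_{p\nmid r}f_rx^{-r},\qquad
\eta=-\sum_{p\nmid r}\sum_{i\geq0}rp^i\phi^i(f_r)\,x^{-rp^i}\frac{dx}{x}\in\Omega_W .
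\]
From the definition and from \eqref{eq:jumps} we get, for $1\leq n\leq h$,
\begin{equation}\label{eq:eta}
\cC\eta=p\eta,\qquad \eta\bmod p^n\text{ has a pole of order exactly }N_n\text{ at }x=0 .
\end{equation}

\section{Logarithmic differentials}\label{sec:log}

The following dimension count is the main step of the proof.

\begin{lemma}\label{lem:count}
Let $0\leq M\leq N$ be multiples of $m$, and let $Q_0\in\Lambda[x^m]$ be monic with $\bar Q_0=x^M$. Let $\beta\in\Omega_\Lambda(Q_0)$ and $\lambda\in\Omega_k(x^N)$ satisfy $\cC\lambda=\bar\beta$. If $M>0$, assume that $\bar\beta$ has a pole of order exactly $M$ at $x=0$. Then there are a monic $Q_1\in\Lambda[x^m]$ and a form $\psi\in\Omega_\Lambda(Q_0Q_1)$ with
\[
\bar Q_1=x^{N-M},\qquad\bar\psi=\lambda,\qquad(\cC-\varpi^{1-1/p})\psi=\beta .
\]
\end{lemma}

\begin{proof}
Write $Q=Q_0Q_1$ and $\psi=P\,dx/Q$. The unknowns are the $d=N/m$ coefficients of $P$ and the $d'=(N-M)/m$ non-leading coefficients of $Q_1$. We must solve
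\[
\cC(PQ^{p-1}dx)=\varpi^{1-1/p}P\,dx+Q\beta .
\]
Both sides are combinations of the forms $x^{mi}dx$ with $0\leq i<d$. Equating the $p$-th powers of their coefficients gives $d$ polynomial equations. They are defined over a complete discrete valuation ring $\Lambda_0\subset\Lambda$ finite over $k[[\varpi]]$, and they cut out a closed subscheme $Z\subset\mathbb{A}^{d+d'}_{\Lambda_0}$. The $k$-points of $Z$ are the pairs $(Q_1,\psi)$ with $\psi\in\Omega_k(x^MQ_1)$ and $\cC\psi=\bar\beta$.

We claim that $\dim Z_k\leq d'$. The polynomials $Q_1$ over $k$ with exactly $c$ distinct factors $x^m-b$, $b\neq0$, form a constructible set of dimension at most $c$. So it suffices to show that the fibre of $Z_k$ over such a $Q_1$ has dimension at most $d'-c$. If the fibre contains a form $\psi$, it is a translate of the kernel of $\cC$ on the $d$-dimensional space $U=\Omega_k(x^MQ_1)$. The image $\cC(U)$ then contains the following forms.
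\begin{itemize}[leftmargin=15pt]
\item The $c$ forms $dx/(x^m-b)$. Indeed, $\cC$ preserves the line $\Omega_k(x^m-b)\subset U$, and it does not kill a form with a non-zero residue.
\item The $M/m$ forms $dx/x^j$ with $j=m,2m,\dots,M$. Indeed, if $M>0$ then $\cC\psi$ has a pole of order $M$ at $0$, so $\psi$ has one of order at least $p(M-1)+1$. Hence $x^{p(M-1)+1}$ divides $x^MQ_1$. Thus $U$ contains $dx/x^{p(j-1)+1}$, whose image is $dx/x^j$.
\end{itemize}
These forms are linearly independent. The kernel therefore has dimension at most $d-c-M/m=d'-c$, which proves the claim.

Let $S$ be the completed local ring of $Z$ at the $k$-point $(x^{N-M},\lambda)$. By Krull's theorem $\dim S\geq(d+d'+1)-d=d'+1$. By the claim, there are $s_1,\dots,s_{d'}$ in the maximal ideal of $S$ such that $S'=S/(s_1,\dots,s_{d'})$ has Artinian special fibre. Then $S'$ is a finite local $\Lambda_0$-algebra of dimension at least one. So it admits a $\Lambda_0$-homomorphism to $\Lambda$, which is necessarily local. This is the required solution.
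\end{proof}

A \emph{weight} is a finitely supported function $e\colon\fm\to\Z_p$ with $e(\zeta a)=\zeta e(a)$. To a weight we attach the form
\[
\omega_e=\sum_ae(a)\frac{dx}{x-[a]}=\sum_{r\geq0}\Big(\sum_ae(a)[a]^r\Big)x^{-r}\frac{dx}{x}\in\Omega_A ,
\]
where $0^0=1$. It satisfies $\cC\omega_e=\omega_e$.

\begin{proposition}\label{prop:weight}
There are a weight $e$ and a form $\eta'\in\Omega_A$ such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item for $1\leq n\leq h$, at most $N_n$ elements $a$ have $e(a)\not\equiv0\pmod{p^n}$;
\item $\omega_e\equiv\mu\eta'$ and $\bar\eta'\equiv\eta$ modulo $q$.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct weights $e_0=0,e_1,\dots,e_h$ with $e_n\equiv e_{n-1}\pmod{p^{n-1}}$, such that $e_n$ is supported on at most $N_n$ points and satisfies (b) modulo $p^n$ for some $\eta'$. Then $e=e_h$ has both properties.

Suppose that $e_{n-1}$ is given, with support $\Sigma$. Put $M=N_{n-1}$, $N=N_n$ and
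\[
Q_0=x^{M-|\Sigma|}\prod_{a\in\Sigma}(x-[a]).
\]
If $m>1$, then $\Sigma$ is stable under $\zeta$ and does not contain $0$. So in all cases $Q_0\in A[x^m]$. By induction the coefficients of the polynomial form $Q_0\omega_{e_{n-1}}$ lie in the ideal $(\mu,p^{n-1})$. Hence
\begin{equation}\label{eq:split}
\omega_{e_{n-1}}=\mu\eta_0+p^{n-1}\eta_1\qquad\text{with }\eta_0,\eta_1\in\Omega_A(Q_0).
\end{equation}
As $\mu$ is a non-zero-divisor modulo $p^{n-1}$, the induction hypothesis also gives
\begin{equation}\label{eq:lambda}
\eta=\bar\eta_0+p^{n-1}\lambda\qquad\text{with }\lambda\in\Omega_W .
\end{equation}
Applying $\cC-1$ to \eqref{eq:split} we find $\mu'(\cC-\xi)\eta_0=-p^{n-1}(\cC-1)\eta_1$. As $\mu'$ is also a non-zero-divisor modulo $p^{n-1}$, there is $\beta\in\Omega_A$ with
\begin{equation}\label{eq:beta}
(\cC-\xi)\eta_0=-p^{n-1}\beta,\qquad(\cC-1)\eta_1=\mu'\beta .
\end{equation}

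We check that $Q_0,\beta,\lambda$, taken modulo $p$, satisfy the hypotheses of lemma \ref{lem:count}. The second equation of \eqref{eq:beta} shows that $\beta\bmod p$ lies in $\Omega_\Lambda(Q_0)$. Since $\bar\eta_0\in\Omega_W(x^M)$, equations \eqref{eq:eta} and \eqref{eq:lambda} show that $\lambda\bmod p$ lies in $\Omega_k(x^N)$. The first equation of \eqref{eq:beta} reduces to
\begin{equation}\label{eq:betabar}
p^{n-1}\bar\beta=p\bar\eta_0-\cC\bar\eta_0 .
\end{equation}
Together with $\cC\eta=p\eta$ this gives $(\cC-p)\lambda=\bar\beta$, so $\cC\lambda\equiv\bar\beta\pmod p$. Finally let $n>1$, and compare the coefficients of $x^{-u}dx/x$ in \eqref{eq:betabar}, where $u=M-1\geq1$. The coefficient in $\cC\bar\eta_0$ is zero, because $pu>u$. The one in $\bar\eta_0$ is non-zero modulo $p^{n-1}$, by \eqref{eq:eta} and \eqref{eq:lambda}. So the one in $\bar\beta$ is non-zero modulo $p$, as required.

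Take $Q_1$ and $\psi$ from lemma \ref{lem:count}. In $\Omega_\Lambda(Q_0Q_1)$ we have
\[
(\cC-1)(\varpi\psi-\eta_1)=\varpi^{1/p}(\cC-\varpi^{1-1/p})\psi-\varpi^{1/p}\beta=0 .
\]
Thus $\varpi\psi-\eta_1$ has the form \eqref{eq:log}. The roots of $Q_0Q_1\in\Lambda[x]$ lie in $\fm$, so the Teichm\"uller lifts of the residues define a weight $e'$. The weight $e_n=e_{n-1}+p^{n-1}e'$ is supported on these roots, of which there are at most $N$. For any lift $\tilde\psi\in\Omega_A$ of $\psi$, equation \eqref{eq:split} gives
\[
\omega_{e_n}\equiv\mu(\eta_0+p^{n-1}\tilde\psi)\pmod{p^n}.
\]
By \eqref{eq:lambda}, the image of $\eta_0+p^{n-1}\tilde\psi$ in $\Omega_W$ is $\eta$ modulo $p^n$.
\end{proof}

\section{Kummer generators}\label{sec:Kummer}

Let $B_0$ be the $p$-adic completion of $W[x]_{(p)}$, a discrete valuation ring with residue field $k(x)$. Extend $\phi$ to $B_0$ by $\phi x=x^p$, and let $G$ act $W$-linearly by $\sigma x=\zeta x$, $\tau x=x$. Let $B$ be the unramified extension of $B_0$ with residue field $k(X)$. Since $B/B_0$ is \'etale, the Frobenius of $k(X)$ and the action of $G$ on $k(X)$ have unique lifts to $B$ extending these maps. By uniqueness the lifts commute.

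We first move $z$ into $B$. For lifts $\tilde c_i\in B$ of $c_i\in k(X)$, the last ghost component
\[
w\colon W_h(k(X))\to B/qB,\qquad(c_0,\dots,c_{h-1})\mapsto\sum_ip^i\tilde c_i^{\,p^{h-1-i}},
\]
is a well defined ring homomorphism. It commutes with $\phi$ and $G$, and it sends $\sum f_r[x]^{-r}$ to $\phi^{h-1}f$. So any lift $\tilde z\in B$ of $w(z)-\sum_{i=0}^{h-2}\phi^if$ satisfies
\begin{equation}\label{eq:z}
\phi\tilde z-\tilde z\equiv f,\qquad\tau\tilde z\equiv\tilde z+1\pmod q .
\end{equation}

For a discrete valuation ring $R\subset\cO$ finite over $W$, put $B_R=R\otimes_WB$. This is a complete discrete valuation ring, with the same uniformizer as $R$ and with residue field $k(X)$. Let $\cB$ be the completion of the union of the $B_R$. It is a valuation ring containing $\cO$.

Put $\cA=A\otimes_WB$. This ring is $p$-torsion free, and $\phi\otimes\phi$, again written $\phi$, lifts the Frobenius of $\cA/p\cA=\Lambda\otimes_kk(X)$. The group $G$ acts on $\cA$ and $\cB$ through $B$, and $\theta$ extends $B$-linearly to an equivariant map $\cA\to\cB$. Set
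\[
I=\bigcup_{a\in\fm}[a]\cA,\qquad D=\phi-\xi .
\]
The ideal $I$ is stable under $G$ and $D$. A non-zero $a\in\fm$ is a non-zero-divisor in $\cA/p\cA$, so
\begin{equation}\label{eq:sat}
I\cap q\cA=qI .
\end{equation}

\begin{lemma}\label{lem:E}
There is a $G$-equivariant homomorphism $E\colon(I,+)\to\cB^\times$ such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $E(\mu\gamma)=E(D\gamma)=1$ for $\gamma\in I$;
\item $E([a]\gamma)\equiv1+a^\sharp\theta(\gamma)$ modulo $(a^\sharp)^2$, for $a\in\fm$ and $\gamma\in\cA$;
\item $\prod_{p\nmid r}E(-[a]^rx^{-r}/r)=1-a^\sharp/x$ for $a\in\fm$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\gamma\in\cA$ consider the Artin--Hasse series
\[
H_\gamma(Y)=\exp\Big(\sum_{i\geq0}\phi^i(\gamma)\frac{Y^{p^i}}{p^i}\Big)=1+\gamma Y+\cdots .
\]
Its coefficients $c_j$ lie in $\cA$, by Dwork's argument. Namely,
\[
H_\gamma(Y)^p=\exp(p\gamma Y)\,(\phi H_\gamma)(Y^p),\qquad\exp(p\gamma Y)\in1+pY\cA[[Y]].
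\]
If $c_1,\dots,c_{j-1}\in\cA$, comparing the coefficients of $Y^j$ gives $pc_j\in p\cA$, since $\phi$ lifts the Frobenius.

We have $H_{[a]\gamma}(Y)=H_\gamma([a]Y)$. So for $\gamma\in I$ the coefficients of $\theta H_\gamma$ tend to zero, and we define $E(\gamma)=(\theta H_\gamma)(1)$. This is an equivariant homomorphism satisfying (b). By \eqref{eq:theta} we have $\theta H_{\mu\gamma}=1$ and $(\theta H_{\xi\gamma})(Y)=(\theta H_{\phi\gamma})(Y^p)$, which gives (a). For (c), substitute $Y=a^\sharp/x$ in the identity $\prod_{p\nmid r}H_{-1/r}(Y^r)=1-Y$ of $\Z_p[[Y]]$, which is checked by taking logarithms.
\end{proof}

Expand $\mu'=\sum_{i\geq0}p^i[a_i]$. All $a_i$ lie in $\fm$, and $a_0=\varpi^{1/p}$. Put
\[
\nu=\sum_{i<h}p^i[a_i]\in I .
\]
Since $\nu\equiv\mu'\pmod q$ and $D\mu'=0$, equation \eqref{eq:sat} gives $D\nu\in qI$.

\begin{lemma}\label{lem:root}
The element $\zeta_q=E(-D\nu/q)$ is a primitive $q$-th root of unity.
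\end{lemma}

\begin{proof}
By lemma \ref{lem:E}(a), $\zeta_q^q=1$. Write $\xi=[a_0]^{p-1}+pv$ with $v\in A$. Then $\bar v=1$, so $v$ is a unit. We have $D[a_0]=-p[a_0]v$ and $\nu-[a_0]\in pI$. Hence $\zeta_q^{q/p}=E([a_0]v)$ by lemma \ref{lem:E}(a), and this is not $1$ by lemma \ref{lem:E}(b).
\end{proof}

Let $e$ be the weight of proposition \ref{prop:weight}. From now on $a$ runs over its support. Choose integers $\ell(a)\equiv e(a)\pmod q$. The coefficient of $dx/x$ in proposition \ref{prop:weight}(b), reduced to $W$, shows that
\begin{equation}\label{eq:sum}
\sum_a\ell(a)\equiv0\pmod q .
\end{equation}

\begin{proposition}\label{prop:Kummer}
There are a finite extension $R$ of $W$ containing $\zeta_q$, elements $c_a$ of its maximal ideal with $c_{\zeta a}=\zeta c_a$, and $y\in B_R^\times$, such that
\[
y^q=F:=\prod_a(1-c_a/x)^{\ell(a)},\qquad\tau y=\zeta_qy .
\]
\end{proposition}

\begin{proof}
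Put $s_r=\sum_a\ell(a)[a]^r$, and consider
\[
\gamma=-\sum_{0<r\leq J,\ p\nmid r}\frac{s_r}{r}\,x^{-r}\in I .
\]
Take $J$ so large that $f_r=0$ for $r>J$ and, using lemma \ref{lem:E}(c), that
\begin{equation}\label{eq:approx}
E(\gamma)\equiv\prod_a(1-a^\sharp/x)^{\ell(a)}\pmod{p^2q}.
\end{equation}
By its Teichm\"uller expansion, an element of $A$ whose image in $W$ is divisible by $q$ lies in $(I\cap A)+qA$. So proposition \ref{prop:weight}(b) gives $-s_r/r\equiv\mu(f_r+\delta_r)$ modulo $q$ for $p\nmid r$, with $\delta_r\in I\cap A$. Thus $\gamma\equiv\mu f+\mu\delta\pmod q$, where $\delta\in I$ is fixed by $\tau$. On the other hand \eqref{eq:z} gives
\[
D(\nu\tilde z)\equiv D(\mu'\tilde z)=\mu(\phi\tilde z-\tilde z)\equiv\mu f\pmod q .
\]
By \eqref{eq:sat} there is therefore $\kappa\in I$ with
\[
q\kappa=\gamma-\mu\delta-D(\nu\tilde z).
\]
Writing $\tau\tilde z=\tilde z+1+qb$ with $b\in B$, we get $\tau\kappa-\kappa=-D\nu/q-D(\nu b)$. By lemma \ref{lem:E}(a), the element $y_0=E(\kappa)$ satisfies
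\[
y_0^q=E(\gamma),\qquad\tau y_0=\zeta_qy_0 .
\]

It remains to descend to a finite extension. Choose $R\ni\zeta_q$ so large that there are $y_1\in B_R$ and $c_a\in R$ with $y_1\equiv y_0$ and $c_a\equiv a^\sharp$ modulo $p^2q$. Since $(\zeta a)^\sharp=\zeta a^\sharp$, we can arrange $c_{\zeta a}=\zeta c_a$. By \eqref{eq:approx}, $F/y_1^q$ lies in $1+p^2qB_R$, so it has a $q$-th root in $1+p^2B_R$. Hence $F=y^q$ with $y\in B_R^\times$ and $y\equiv y_0\pmod{p^2}$. Now $\tau y/y$ is a $q$-th root of unity congruent to $\zeta_q$ modulo $p^2$, so it equals $\zeta_q$.
\end{proof}

\section{Lifting the HKG-cover}\label{sec:lift}

\begin{proof}[Proof of theorem \ref{th:main}]
\emph{Suppose that $u_1\equiv-1\pmod m$.} Take $R,F,y$ from proposition \ref{prop:Kummer}, and put $K=\Frac R$ and $L=K(x,y)\subset\Frac B_R$. By lemma \ref{lem:root}, $L/K(x)$ is Galois with group $C_q$. Since $\ell(\zeta a)\equiv\zeta\ell(a)\pmod q$, we have $\sigma F\in F^jK(x)^{\times q}$ for an integer $j\equiv\zeta\pmod q$. So $L$ is stable under $G$.

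The element $y$ also generates the degree $q$ extension $\Frac B_R/\Frac(R\otimes_WB_0)$. Hence the Gauss valuation of $K(x)$ has a unique extension to $L$. It has ramification index one, and its residue field is $k(X)$ with the given action of $G$.

Let $\cX$ be the normalization of $\PP^1_R$ in $L$, a flat projective $R$-curve on which $G$ acts. By the last paragraph, $\cX_k$ is irreducible and generically reduced. It has no embedded points, because $\cX$ is normal. So $\cX_k$ is an integral curve with normalization $X$. It follows that the smooth curve $\cX_K$ is geometrically connected, and that its genus is
\[
\tilde g=p_a(\cX_k)\geq g,
\]
with equality only if $\cX_k=X$.

A point at which $F$ has order $\ell$ contributes
\[
q-\gcd(q,\ell)=\sum_{1\leq n\leq h,\ p^n\nmid\ell}(p^n-p^{n-1})
\]
to the Riemann--Hurwitz formula for $y^q=F$. By \eqref{eq:sum}, the divisor of $F$ is $\sum_a\ell(a)(c_a)$ modulo $q$. So proposition \ref{prop:weight}(a) and \eqref{eq:genus} give
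\begin{equation}\label{eq:compare}
2\tilde g-2\leq-2q+\sum_{n=1}^h(p^n-p^{n-1})N_n=2g-2 .
\end{equation}
Therefore $\cX_k=X$, and $\cX$ is smooth over $R$. The action of $G$ on $\widehat{\cO}_{\cX,P_0}\cong R[[T]]$ is the required lift.

\smallskip
\emph{Suppose that $G$ is cyclic.} This case reduces to $m=1$ by a standard argument. Choose $t$ to be an eigenvector of $\sigma$. By the first part, the action of $C_q$ on $k[[t^m]]$ lifts to some $R[[Y]]$. After enlarging $R$, Weierstrass preparation gives a fixed point of $\tau$ in the open unit disc, which we move to $Y=0$. Then $\tau Y=YU$, where $U\equiv1$ modulo the maximal ideal of $R[[Y]]$. Put $T^m=Y$ and $\tau T=TU^{1/m}$, taking the root congruent to $1$. The quotient $\tau^qT/T$ is an $m$-th root of unity congruent to $1$, so it equals $1$. Letting $\sigma$ act on $T$ by the same root of unity as on $t$, we obtain a lift.

\smallskip
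\emph{Suppose that $G$ is not cyclic and that the action lifts to $R[[T]]$.} We use the usual count of fixed points in the open unit disc over an algebraic closure of $\Frac R$. In characteristic zero the stabilizer of a point acts faithfully on the tangent line. So stabilizers are cyclic and fixed points are simple. By Weierstrass preparation, an element $\rho\neq1$ of $G$ has exactly $\ord_t(\rho t-t)$ fixed points. Thus $\tau$ has $u_1+1$ fixed points, which are permuted by $C_m$. Each $\sigma^j\neq1$ has a single fixed point, namely that of $\sigma$. This point is not fixed by $\tau$, since $G$ is not cyclic. Hence $C_m$ acts freely on the fixed points of $\tau$, and $m\mid u_1+1$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:dihedral}]
Here $m=2$ and $\zeta=\alpha=-1$. Since $f_{u_1}\neq0$, lemma \ref{lem:form} gives $(-1)^{u_1}=-1$. So $u_1$ is odd, and theorem \ref{th:main} applies.
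\end{proof}

\subsection{Examples}

We return to the two actions declared non-liftable in \cite[\S5.1]{KT}, where $p=5$ and $h=3$.

The first is an action of a non-cyclic group $C_{125}\rtimes C_4$ with lower jumps $1,21,521$. Since $4\nmid1+1$, it does not lift. This agrees with \cite{KT}, where it is noted that the KGB obstruction already detects it.

The second has group $D_{125}$ and lower jumps $9,189,4689$. One such action is given by
\[
\phi z-z=[x]^{-9},\qquad\tau(x,z)=(x,z+1),\qquad\sigma(x,z)=(-x,-z).
\]
By \eqref{eq:jumps} its upper jumps are $9,45,225$, so its lower jumps are $9$, $9+5\cdot36=189$ and $189+25\cdot180=4689$. For any action with these jumps, $(N_1,N_2,N_3)=(10,46,226)$ and $g=11656$. The proof of theorem \ref{th:main} lifts the HKG-curve together with its $D_{125}$-action. Since equality holds in \eqref{eq:compare}, the cover $y^{125}=F$ has $10$ branch points of index $125$, $36$ of index $25$ and $180$ of index $5$.

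Consequently the necessary condition for lifting proposed in \cite[Criterion~6]{KT}, which this curve violates, is false as well. That condition requires the odd-dimensional indecomposable summands of $H^0(X,\Omega_X)$ to be matched in pairs of total dimension at most $q$. It is derived from the assertion that a $k[D_q]$-module has a lift without $\tau$-invariants only if such a matching exists.

The following example of Dang and Vasiu \cite{DV} shows that this assertion fails. Let $d$ be odd with $q/2<d<q$. The module induced from the $k[C_q]$-module $k[\tau]/(\tau-1)^d$ has two indecomposable summands, both of dimension $d$, and $2d>q$. Yet it lifts to the module induced from $R[\tau]/\prod_{i=1}^d(\tau-\zeta_q^i)$, on which $\tau$ has no non-zero invariants.

\end{document}
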